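\documentclass{llncs}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathop{\bf E\/}}
\renewcommand{\Pr}{\mathop{\bf Pr\/}}
\newcommand{\eps}{\epsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{The query complexity of the trace of a matrix function:\\ Krylov methods are optimal against all adaptive linear measurements}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
Suppose that a symmetric $n\times n$ matrix $A$ with $\|A\|\le 1$ is accessible only through queries $x^TAx$. We determine how many adaptive queries are needed to estimate $\tr f(A)$ within $\pm\eps n$. Let $d$ be the degree needed to approximate $f$ within $\eps$ by a polynomial. The standard method computes $O(d)$ matrix-vector products, at a cost of $O(nd)$ queries. We show that this is optimal whenever $d$ is at least a large multiple of $\log n$ and $\Lip(f)/\eps$ is at most a small power of $n$.
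\begin{enumerate}
\item Up to an arbitrarily small relative change in $\eps$, estimating $\tr f(A)$ takes $\Theta(nd)$ queries, and so does approximating $f(A)b$. The lower bound allows \emph{arbitrary} linear measurements of $A$, exact real answers and unlimited adaptivity.
\item In the same range of parameters, this gives the following tight bounds:
\begin{enumerate}
\item $\Theta(n\sqrt\kappa\log\frac1\eps)$ for the log-determinant, the trace of the inverse, and positive definite linear systems with condition number $\kappa$;
\item $\Theta(n/\eps)$ for the nuclear norm.
\end{enumerate}
\end{enumerate}
Earlier techniques for these problems gave $\Omega(d)$ for adaptive queries, or at most $\Omega(n)$ by reduction to nonadaptive sketches. Our main tool is a polynomial method: the acceptance probability of a $t$-query algorithm is nearly a polynomial of degree $O(t/n+\log n)$ in an eigenvalue hidden inside a Gaussian matrix.
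\end{abstract}

\section{Introduction}

For a function $f$ and a symmetric matrix $A$ with eigenvalues $\lambda_1,\ldots,\lambda_n$, we consider the problem of estimating
\[
\tr f(A)=\sum_{i=1}^n f(\lambda_i)
\]
with a randomized algorithm that learns one number $x^TAx$ per query. Wimmer, Wu and Zhang~\cite{WWZ14} settled the case $f(x)=x$. They showed that the classical estimators~\cite{Hut89,AT11} are asymptotically optimal, even against adaptive and nonlinear algorithms. The first application they name, however, is the trace of a \emph{function} of a matrix. Log-determinants, traces of inverses and Schatten norms are all of this form, and here the oracle gives access to $A$ and not to $f(A)$.

The standard approach is a Krylov method~\cite{HMS15,UCS17}. One approximates $f$ by a polynomial $p$ of degree $d$ and evaluates $b^Tp(A)b$ at a random vector $b$. This takes $O(d)$ matrix-vector products, and hence $O(nd)$ scalar queries. But an algorithm that pays per scalar need not compute whole products. It can read a few coordinates of $Ax$, update $x$ at once, and continue, as the Gauss--Seidel method does. It can also compress each product by a random sketch. Such freedom does help. Braverman et al.~\cite{BCK18} estimate $\tr A^p$, for fixed $p$, with $O(n^{1-1/(p-1)})$ adaptive queries, which is less than the cost of a single product.

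Known lower bounds are of three kinds. The first kind counts matrix-vector products~\cite{SER18,BHSW20}. Chewi et al.~\cite{CDLLN24} reduced adaptive algorithms to block Krylov methods, and Derezi\'nski, Epperly and Meyer~\cite{DEM26} used this reduction to show that $\Omega(d)$ products are necessary for a general $f$ when $n$ is large. For quadratic forms this gives only $\Omega(d)$ queries. The second kind concerns nonadaptive sketches~\cite{LNW14,LW16}. Most recently, Yang~\cite{Yan26} proved that sketching the nuclear norm takes $n^2/\mathrm{polylog}(n)$ measurements. On rotation-invariant inputs, $t$ adaptive quadratic forms can be simulated by $O(t^2)$ nonadaptive ones~\cite[Lemma 14]{NSW22}, so these results carry over to adaptive queries. They can never give more than $\Omega(n)$, since $n^2$ nonadaptive queries reveal $A$. The third kind bounds the number of rounds of linear measurements, as Kacham and Woodruff~\cite{KW23} do for matrix recovery. It says little when each query may depend on all earlier answers.

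This leaves the questions asked in~\cite{WWZ14} open for matrix functions. Can adaptive queries and nonlinear processing beat the standard method? Must the dimension and the degree multiply? We are not aware of any earlier superlinear lower bound for adaptive queries at the accuracies considered here. Informally, we prove the following.
\begin{enumerate}
\item Once the degree is at least a large multiple of $\log n$, the standard method is optimal up to a constant factor, for every $f$ that is not too steep. This holds even against queries $\tr(MA)$ with arbitrary matrices $M$.
\item The same is true for computing $f(A)b$. In particular, for positive definite systems, no method based on linear measurements of $A$ beats the worst-case cost of the classical Krylov solvers by more than a constant factor.
\end{enumerate}
A matrix-vector product consists of $n$ linear measurements. So in this range our results contain the $\Omega(d)$ bound for products, and they show that the algorithm also needs a constant fraction of the $n$ numbers that each product returns.

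\subsection{Problem Definitions}

Let $\Sym_n$ be the space of real symmetric $n\times n$ matrices, with $\ip{A}{B}=\tr(AB)$. We write $\|\cdot\|$ and $\|\cdot\|_F$ for the operator and Frobenius norms, and $|\cdot|$ for the length of a vector.

\begin{definition}[query algorithm]
A \emph{linear query} specifies $M\in\Sym_n$ and receives the real number $\ip{M}{A}$. It is a \emph{quadratic form query} if $M=xx^T$. A $t$-query algorithm makes at most $t$ queries. Each query, and the output, is an arbitrary measurable function of the earlier answers and of the algorithm's random coins.
\end{definition}

\begin{definition}[$\eps$-estimator]
Let $f:[-1,1]\to\R$. An algorithm is an \emph{$\eps$-estimator for $f$} if, for every $A\in\Sym_n$ with $\|A\|\le1$, its output is within $\eps n$ of $\tr f(A)$ with probability at least $2/3$.
\end{definition}

\begin{definition}[approximate degree]
Let $E_d(f)$ be the minimum of $\max_{[-1,1]}|f-p|$ over polynomials $p$ of degree at most $d$. Let $\deg_\eps(f)$ be the least $d$ with $E_d(f)\le\eps$. We write $\Lip(f)$ for the Lipschitz constant of $f$.
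\end{definition}

\subsection{Main Results}There are absolute constants $c,C>0$ for which the next two theorems hold. In both, $\eta\in(0,1)$ is arbitrary, $n$ is sufficiently large in terms of $\eta$ alone, and $f$ and $\eps>0$ satisfy $\Lip(f)\le n^c\eps$. The constants hidden by $\Omega$ are absolute.

\begin{theorem}\label{thm:main1}
If $\deg_{(1+\eta)\eps}(f)\ge C\log n$, then every $\eps$-estimator for $f$ makes
\[
\Omega\big(\eta\, n\deg_{(1+\eta)\eps}(f)\big)
\]
linear queries. Conversely, there is an $\eps$-estimator for $f$ that makes at most $n(\deg_{(1-\eta)\eps}(f)+1)$ quadratic form queries.
\end{theorem}

\begin{theorem}\label{thm:main2}
Suppose that for every $b\in\R^n$ and every $A\in\Sym_n$ with $\|A\|\le 1$, an algorithm that is given $b$ outputs $v$ with $|v-f(A)b|\le\eps|b|$ with probability at least $2/3$. If $\deg_{(1+\eta)\eps}(f)\ge C\log n$, then it makes $\Omega(\eta\, n\deg_{(1+\eta)\eps}(f))$ linear queries. Conversely, $2n\deg_\eps(f)$ quadratic form queries suffice.
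\end{theorem}

\begin{corollary}\label{cor:main}
There are absolute constants $\eps_0,C'>0$ such that the following bounds hold for large $n$ and $0<\eps\le\eps_0$, both for linear queries and for quadratic form queries.
\begin{enumerate}
\item Let $\kappa\ge2$, $\kappa/\eps\le n^c$ and $\sqrt\kappa\log\frac1\eps\ge C'\log n$. On matrices with spectrum in $[1,\kappa]$, each of the following tasks has query complexity $\Theta(n\sqrt\kappa\log\frac1\eps)$: estimating $\log\det A$ within $\pm\eps n$; estimating $\tr A^{-1}$ within $\pm\eps n$; finding $v$ with $|Av-b|\le\eps|b|$.
\item Let $C'\log n\le1/\eps\le n^c$. On matrices with $\|A\|\le1$, estimating the nuclear norm within $\pm\eps n$ has query complexity $\Theta(n/\eps)$.
\end{enumerate}
\end{corollary}

The upper bounds are the standard algorithms; our contribution is the lower bounds. Some lower limit on the degree is necessary in Theorem~\ref{thm:main1}, because bounded degree costs only $o(n)$ queries~\cite{BCK18}. Some upper limit is also necessary, because $O(n^2)$ queries reveal $A$. Our exponent $c$ is small, and we do not prove that the bound persists up to degree $n$.

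\subsection{Proof Techniques Overview}

The arguments for matrix-vector products use the fact that the input remains rotation invariant on the subspace that the algorithm has not touched. A single linear query can touch every direction, so we need a different approach.

We hide one eigenvalue $x$, with a random eigenvector, inside an $N\times N$ Gaussian matrix whose spectrum fills $[-2,2]$. We prove that the acceptance probability of any $qN$-query algorithm is within $N^{-2}$ of a polynomial in $x$ of degree $O(q+\log N)$. The error is small enough that we can change a constant fraction of the eigenvalues, one at a time. Thus two spectra with enough equal moments are indistinguishable. Duality then turns this into a bound in terms of approximate degree, as in~\cite{CL11,CDLLN24,DEM26}.

To obtain the polynomial, we first run the algorithm on a pure Gaussian matrix. Let $Y$ be the part of the matrix that it has measured. We show that $Y\approx S+S^T$, where $S$ is nearly a contraction. For the Lanczos method, $S$ is the shift from each Lanczos vector to the next. The key observation is a dimension count: $N/2$ queries can reveal only about half of the squared length of the product of the matrix with a newly discovered vector. It follows that $S^k$ is small once $k$ is a large multiple of $q+\log N$, however the queries are chosen.

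These statements hold only up to errors $N^{-\Omega(1)}$, which are far too large for the hybrid argument. We remove this loss by analyticity. The Hermite coefficients of the likelihood ratio are governed by the inverse of a matrix $T(\xi)\approx(I-\xi S^T)(I-\xi S)$. This matrix is invertible on a complex disk of radius larger than $1$, and Cauchy's estimate makes the high coefficients decay geometrically.

Some ingredients are familiar. Hermite expansions and second moments of spiked models are standard in hypothesis testing~\cite{KWB22}. The matrix $T(\xi)$ has the form of a Bethe Hessian~\cite{SKZ14}.

\subsection{Organization}
Section~\ref{sec:pre} collects notation and tools. Section~\ref{sec:depth} analyzes an algorithm on a Gaussian matrix. Section~\ref{sec:poly} proves the polynomial approximation. Section~\ref{sec:lb} proves Theorems~\ref{thm:main1} and~\ref{thm:main2}, and Section~\ref{sec:app} proves Corollary~\ref{cor:main}.

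\section{Preliminaries}\label{sec:pre}

In Sections~\ref{sec:pre}--\ref{sec:poly}, $N$ is a large even integer, and
\[
\sigma^2=2/N,\qquad L=N^{c_0},\qquad t=qN\quad\text{with $q$ an integer, } 1\le q\le L .
\]
Here $c_0>0$ is a small absolute constant. We write $\poly(L)$ for a deterministic quantity bounded by $L$ to an absolute power that does not depend on $c_0$. We choose $c_0$ so small that each of the finitely many such quantities below is $o(N^{1/6})$. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $\exp(-N^{\Omega(1)})$. We take union bounds over $N^{O(1)}$ such events without comment. The form $\ip{\cdot}{\cdot}$ is extended bilinearly to complex matrices.

\begin{definition}[GOE]
A GOE matrix $G\in\Sym_N$ has independent $N(0,\sigma^2)$ coordinates in any orthonormal basis of $\Sym_N$.
\end{definition}

We have $\Pr(\|G\|>2+x)\le2e^{-Nx^2/4}$ for $x>0$~\cite{DS01}. The vector $Gw$ has covariance $(|w|^2I+ww^T)/N$. Hence, for orthonormal $M_j\in\Sym_N$ and any orthogonal projection $\Pi$ of $\R^N$,
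\begin{equation}\label{eq:basis}
\sigma^2\sum_j|\Pi M_jw|^2\le\E|\Pi Gw|^2\le\frac{\operatorname{rank}\Pi+1}{N}\,|w|^2 .
\end{equation}
Bessel's inequality gives, for all matrices $X,X'$,
\begin{equation}\label{eq:bessel}
\sum_j\|XM_jX'\|_F^2\le\|X\|_F^2\|X'\|_F^2 .
\end{equation}

\begin{definition}[transcript]
Consider a deterministic $t$-query algorithm. By Gram--Schmidt and padding, we may assume that it makes exactly $t$ orthonormal queries $M_1,\ldots,M_t$. Its \emph{transcript} is the list of answers $y_1,\ldots,y_t$. Put
\[
Y_j=\sum_{i\le j}y_iM_i,\qquad K_j=\sigma^2\sum_{i\le j}M_i^2,\qquad Y=Y_t,\qquad K=K_t,
\]
and let $P$ be the orthogonal projection of $\Sym_N$ onto the span of the queries.
\end{definition}

On a GOE input the $y_j$ are independent $N(0,\sigma^2)$ variables. Given the transcript, the input is distributed as $Y+G'-P(G')$, with $G'$ an independent GOE matrix. Both facts follow by induction on the number of queries. Note that $\tr K=2q$, and that $\|K\|\le1+1/N$ by~\eqref{eq:basis}.

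\begin{lemma}\label{lem:conc}
Let $\chi_j=y_j/\sigma$ for all $j$, or $\chi_j=y_j^2/\sigma^2-1$ for all $j$. Let $B_j$ be complex matrices of a common size at most $N^{O(1)}$, with $B_j$ determined by $y_1,\ldots,y_{j-1}$. Fix $v>0$. On a GOE input, w.o.p.\ the following implication holds. If $\|\sum_jB_jB_j^*\|\le v$ and $\|\sum_jB_j^*B_j\|\le v$ (for instance, if $\sum_j\|B_j\|_F^2\le v$), then $\|\sum_{j\le s}\chi_jB_j\|\le L\sqrt v$ for all $s$.
\end{lemma}
\begin{proof}
Replace $B_j$ by $0$ from the first index at which a partial sum violates the hypothesis. Then $\|B_j\|\le\sqrt v$ for all $j$. Truncate $\chi_j$ at $L^{1/3}$ and recenter it. W.o.p.\ this changes the sums by $o(\sqrt v)$. The matrix Freedman inequality~\cite{Tro11} states that a $d_1\times d_2$ matrix martingale, with increments of norm at most $R$ and row and column variations at most $v'$, ever reaches norm $x$ with probability at most $(d_1+d_2)\exp(-\frac{x^2/2}{v'+Rx/3})$. Apply it with $R=2L^{1/3}\sqrt v$, $v'=2v$ and $x=L\sqrt v/2$. \qed
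\end{proof}

\begin{lemma}\label{lem:slow}
Let $\mathcal X_1,\ldots,\mathcal X_t$ be linear maps from $\Sym_N$ to a Hilbert space. Suppose that, in Hilbert--Schmidt norm, each $\mathcal X_j$ is at most $\poly(L)$, and $\mathcal X_i-\mathcal X_j$ is at most $\poly(L)N^{-1/4}$ whenever $|i-j|\le\sqrt N$. Then $\sum_j|\mathcal X_j(M_j)|^2\le\poly(L)\sqrt N$.
\end{lemma}
\begin{proof}
Split the indices into $O(q\sqrt N)$ intervals of length at most $\sqrt N$, and freeze $\mathcal X_j$ on each interval. By Bessel's inequality each interval then contributes at most $\poly(L)$. Freezing costs a factor $2$ and an additional $t\cdot\poly(L)N^{-1/2}$. \qed
\end{proof}

We use two facts about Gaussian space~\cite{Jan97}. The first is hypercontractivity: a complex polynomial $Q$ of degree at most $4$ in independent standard Gaussians satisfies $\E|Q|^l\le(2l^2\|Q\|_2)^l$ for integers $l\ge1$. The second concerns the Mehler kernel
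\[
m_r(\alpha,\beta)=(1-r^2)^{-1/2}\exp\Big(\frac{2r\alpha\beta-r^2\alpha^2-r^2\beta^2}{2(1-r^2)}\Big),\qquad |r|<1 .
\]
The function $m_\gamma(\alpha,\cdot)$ is the density of $N(\gamma\alpha,1-\gamma^2)$ with respect to $N(0,1)$. If $z,z'$ are standard Gaussians with correlation $r$, then
\begin{equation}\label{eq:mehler}
\E[m_\gamma(\alpha,z)\,m_\gamma(\beta,z')]=m_{\gamma^2r}(\alpha,\beta).
\end{equation}

From approximation theory~\cite{DL93} we use Jackson's bound $E_d(f)=O(\Lip(f)/(d+1))$ and the following consequence of the Hahn--Banach theorem.

\begin{proposition}\label{prop:dual}
For every continuous $f$ and every $d\ge0$, there are probability measures $\mu,\nu$ on $[-1,1]$ that have the same moments up to degree $d$ and satisfy $\int f\,d\mu-\int f\,d\nu=2E_d(f)$.
\end{proposition}

\section{Any $qN$ queries have Krylov depth $O(q+\log N)$}\label{sec:depth}

In this section a deterministic $t$-query algorithm runs on a GOE matrix. Define
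\[
k_0=8(q+\lceil\log N\rceil)+1,\qquad \rho=L^{1/k_0},\qquad T_j(\xi)=I-\xi Y_j+\xi^2K_j ,
\]
and $T=T_t$. Note that $k_0=O(L)$ and $1<\rho\le2$. On a disk around $0$ where $T_j$ is invertible, let
\[
\Lambda_j(\xi)=-\tfrac12\log\det T_j(\xi)+\tfrac14\xi^2\tr K_j ,
\]
using the analytic branch that vanishes at $0$. Put $\Lambda=\Lambda_t$.

\begin{theorem}\label{thm:depth}
With probability at least $1-N^{-10}$, for all complex $\xi$ with $|\xi|\le\rho$, the matrix $T(\xi)$ is invertible and
\[
\|T(\xi)^{-1}-I\|_F\le\poly(L),\qquad |\Lambda(\xi)|\le8\sqrt{\log N}.
\]
\end{theorem}

We prove this in four lemmas. The first constructs the matrix $S$ from the overview. Put $\delta=L^{-5}$.

\begin{lemma}\label{lem:factor}
There are real matrices $S_0=0,S_1,\ldots,S_t$ such that w.o.p., for all $s\le s'\le t$,
\begin{enumerate}
\item[(i)] $\|Y_s-S_s-S_s^T\|\le\delta$;
\item[(ii)] $\|S_s^TS_s-K_s\|\le\delta$;
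\item[(iii)] $\|K_s^{1/2}(S_{s'}-S_s)\|\le\delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Split the queries into $J=\lceil L^{14}\rceil$ consecutive windows of at most $2t/J$ queries each. Let $\Delta_w$ be the increment of $K_j$ over window $w$. It is positive semidefinite, with trace at most $4q/J$. Let $H_w$ be the orthogonal projection onto the span of all eigenvectors of $\Delta_1,\ldots,\Delta_w$ with eigenvalue greater than $J^{-2}$, and let $H_0=0$. These projections increase, and
\[
\|H_J\|_F^2=\operatorname{rank}H_J\le J^2\tr K\le\poly(L).
\]
For a query $j$ in window $w$, put $\Pi_j=H_{w-1}$ and $\Pi_j^\perp=I-\Pi_j$. These are determined before $y_j$ is seen. Define
\[
S_s=\sum_{j\le s}y_jM_j\Pi_j,\qquad V=\sigma^2\sum_{j\le t}\Pi_j^\perp M_j^2\Pi_j^\perp .
\]
Write $I-H_{w-1}=(H_w-H_{w-1})+(I-H_w)$. For every unit vector $v$ we get
\begin{align*}
v^TVv&=\sum_w|\Delta_w^{1/2}(I-H_{w-1})v|^2\\
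&\le\sum_w\Big(\frac{8q}{J}|(H_w-H_{w-1})v|^2+\frac{2}{J^2}\Big)\le10L^{-13}.
\end{align*}

For (i), we have
\[
Y_s-S_s-S_s^T=\sum_{j\le s}y_j\Pi_j^\perp M_j\Pi_j^\perp-\sum_{j\le s}y_j\Pi_jM_j\Pi_j .
\]
Since $\sigma^2\sum_j(\Pi_j^\perp M_j\Pi_j^\perp)^2\preceq V$, Lemma~\ref{lem:conc} bounds the first sum by $O(L^{-11/2})$. By~\eqref{eq:bessel},
\[
\sum_j\|\Pi_jM_j\Pi_j\|_F^2\le\sum_j\|H_JM_jH_J\|_F^2\le\poly(L),
\]
so Lemma~\ref{lem:conc} bounds the second sum by $\poly(L)N^{-1/2}$.

For (iii), the matrix in question is $\sum_{s<j\le s'}y_jK_s^{1/2}M_j\Pi_j$. By~\eqref{eq:bessel},
\[
\sum_j\|K_s^{1/2}M_j\Pi_j\|_F^2\le\tr K\cdot\operatorname{rank}H_J\le\poly(L).
\]
Lemma~\ref{lem:conc} again gives the bound $\poly(L)N^{-1/2}$.

For (ii), expand $S_s^TS_s$ as
\[
\sigma^2\sum_{j\le s}\Pi_jM_j^2\Pi_j+\sum_{j\le s}(y_j^2-\sigma^2)\Pi_jM_j^2\Pi_j+\sum_{j\le s}y_j\big(S_{j-1}^TM_j\Pi_j+\Pi_jM_jS_{j-1}\big).
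\]
The first sum differs from $K_s$ by $\sigma^2\sum_{j\le s}(\Pi_j^\perp M_j^2+\Pi_jM_j^2\Pi_j^\perp)$. By Cauchy--Schwarz, the norm of this difference is at most
\[
\|V\|^{1/2}\big(2\|K\|^{1/2}+\|V\|^{1/2}\big)=O(L^{-13/2}).
\]
The second sum has norm at most $L\sigma^2\sqrt t$ by Lemma~\ref{lem:conc}.

For the third sum, apply Lemma~\ref{lem:conc} to the matrices $M_j\Pi_j$ viewed as vectors. It gives $\|S_i-S_j\|_F\le L\sigma|i-j|^{1/2}$ for all $i,j$. So Lemma~\ref{lem:slow} applies to the maps $M\mapsto S_{j-1}^TMH_J$, and
\[
\sum_j\|S_{j-1}^TM_j\Pi_j\|_F^2\le\poly(L)\sqrt N .
\]
By Lemma~\ref{lem:conc}, the third sum has norm at most $\poly(L)N^{-1/4}$. All of these errors are $o(\delta)$. \qed
\end{proof}

The next lemma is the dimension count. It holds for every orthonormal sequence of queries.

\begin{lemma}\label{lem:half}
Let $s\le s'\le s+N/2$ and $\theta=\frac12+\frac1N$. For all $w,w'\in\R^N$,
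\[
w^TK_{s'}w\le\theta|w|^2+\big(\sqrt\theta\,|w'|+|K_s^{1/2}(w-w')|\big)^2 .
\]
\end{lemma}
\begin{proof}
Let $\Pi$ be the orthogonal projection onto a subspace of dimension $N/2$ that contains $M_jw$ for all $s<j\le s'$. Then
\[
w^TK_{s'}w=\sigma^2\sum_{j\le s'}|\Pi M_jw|^2+\sigma^2\sum_{j\le s}|(I-\Pi)M_jw|^2 .
\]
The first term is at most $\theta|w|^2$ by~\eqref{eq:basis}. In the second term, write $w=w'+(w-w')$, use the triangle inequality, and apply~\eqref{eq:basis} to $w'$ and $I-\Pi$. \qed
\end{proof}

\begin{lemma}\label{lem:resolvent}
W.o.p., for all $j\le t$ and $|\xi|\le\rho$, the inverse $R_j=T_j(\xi)^{-1}$ exists and $\|R_j-I\|_F\le\poly(L)$.
\end{lemma}
\begin{proof}
Assume the conclusions of Lemma~\ref{lem:factor}, and that $|y_i|\le L\sigma$ for all $i$. Fix $j$. Put $S=S_j$, and $s_i=\min(j,iN/2)$ for $0\le i\le2q$. By (ii), every $S_s$ has norm at most $1+\delta$. Hence $\|S^k\|\le2$ for $k\le k_0$.

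For a unit vector $v$ and $i\ge1$, apply Lemma~\ref{lem:half} with $s=s_{i-1}$, $s'=s_i$, $w=S_{s_i}v$ and $w'=S_{s_{i-1}}v$. By (iii), both $|K_{s_{i-1}}^{1/2}(w-w')|$ and $|K_{s_i}^{1/2}(Sv-w)|$ are at most $\delta$. By (ii), $|w|^2\le v^TK_{s_i}v+\delta$ and $|w'|^2\le v^TK_{s_{i-1}}v+\delta$. Therefore
\begin{equation}\label{eq:age}
S^TK_{s_i}S\preceq\tfrac12K_{s_i}+\tfrac12K_{s_{i-1}}+O(\delta)I .
\end{equation}
Let $e_{k,i}=\|(S^k)^TK_{s_i}S^k\|$. Then $e_{k,0}=0$ and $e_{0,i}\le2$. For $k<k_0$, inequality~\eqref{eq:age} gives $e_{k+1,i}\le\frac12e_{k,i}+\frac12e_{k,i-1}+O(\delta)$. By induction,
\[
e_{k,i}\le2\Pr\big(\mathrm{Binomial}(k,\tfrac12)<i\big)+O(k\delta).
\]
Take $k=k_0-1$ and $i=2q\le k/4$. By Hoeffding's inequality the probability is at most $e^{-k/8}\le1/N$. Since $s_{2q}=j$, part (ii) yields
\[
\|S^{k_0}\|^2\le e_{k_0-1,2q}+4\delta=O(L^{-4}).
\]

For $|\xi|\le\rho$ we now have $\|(\xi S)^{k_0}\|=O(1/L)\le\frac12$, and so
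\[
\|(I-\xi S)^{-1}\|\le2\sum_{k<k_0}\rho^k\|S^k\|=O(L^2).
\]
By (i) and (ii), $T_j(\xi)$ is within $O(\delta)$ of $(I-\xi S^T)(I-\xi S)$, whose inverse has norm $O(L^4)$. As $\delta L^4=o(1)$, the matrix $R_j$ exists and has norm $O(L^4)$. Finally, $R_j-I=R_j(\xi Y_j-\xi^2K_j)$, and both $\|Y_j\|_F$ and $\|K_j\|_F$ are at most $\poly(L)$. \qed
\end{proof}

\begin{lemma}\label{lem:det}
W.o.p., $|\Lambda(\xi)-\frac12\xi\tr Y|\le1$ for all $|\xi|\le\rho$.
\end{lemma}
\begin{proof}
Assume the conclusion of Lemma~\ref{lem:resolvent}, and that $|y_i|\le L\sigma$ for all $i$. Then the function in question has derivative at most $N\poly(L)$. So it suffices to prove an $o(1)$ bound for each fixed $\xi$ in an $N^{-2}$-net of the disk.

Write $R=R_{j-1}$, $M=M_j$ and $\Gamma_{j-1}=R_{j-1}-I$. The matrix
\[
X=R(T_j-T_{j-1})=R(-\xi y_jM+\xi^2\sigma^2M^2)
\]
has $\|X\|_F\le\poly(L)N^{-1/2}$, and $\tr\log(I+X)=\tr X-\frac12\tr X^2+O(\|X\|_F^3)$. Hence, up to an error $\poly(L)N^{-3/2}$,
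\[
\Lambda_j-\Lambda_{j-1}=\frac\xi2y_j\tr(RM)+\frac{\xi^2}{4}\Big(y_j^2\tr(RMRM)-2\sigma^2\tr(RM^2)+\sigma^2\Big).
\]
Since $\tr M^2=1$, we have
\[
\tr(RMRM)-2\tr(RM^2)+1=\tr(\Gamma_{j-1}M\Gamma_{j-1}M).
\]
Summing over $j$, we find that $\Lambda-\frac12\xi\tr Y$ equals, up to $o(1)$,
\begin{multline*}
\frac\xi2\sum_jy_j\ip{\Gamma_{j-1}}{M_j}+\frac{\xi^2}4\sum_j(y_j^2-\sigma^2)\tr\big((R_{j-1}M_j)^2\big)\\
+\frac{\xi^2\sigma^2}4\sum_j\ip{\Gamma_{j-1}M_j\Gamma_{j-1}}{M_j}.
\end{multline*}
The identity $\Gamma_i-\Gamma_j=R_i(T_j-T_i)R_j$ gives $\|\Gamma_i-\Gamma_j\|_F\le\poly(L)N^{-1/4}$ for $|i-j|\le\sqrt N$. By Lemma~\ref{lem:slow},
\[
\sum_j|\ip{\Gamma_{j-1}}{M_j}|^2+\sum_j\|\Gamma_{j-1}M_j\Gamma_{j-1}\|_F^2\le\poly(L)\sqrt N .
\]
Lemma~\ref{lem:conc} now bounds the first term by $\poly(L)N^{-1/4}$ and the second by $\poly(L)N^{-1/2}$. (When applying it, we set a coefficient to $0$ if $R_{j-1}$ does not exist.) By Cauchy--Schwarz, the third term is at most $\sigma^2\sqrt t\cdot\poly(L)N^{1/4}=o(1)$. \qed
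\end{proof}

\begin{proof}[of Theorem~\ref{thm:depth}]
We have $\tr Y=\sum_jy_j\tr M_j$, and $\sigma^2\sum_j(\tr M_j)^2\le\sigma^2N=2$ by Bessel's inequality. Thus $\E e^{\lambda\tr Y}\le e^{\lambda^2}$ for all real $\lambda$, and
\[
\Pr\big(|\tr Y|>7\sqrt{\log N}\big)\le2N^{-12}.
\]
Combine this with Lemmas~\ref{lem:resolvent} and~\ref{lem:det}. \qed
\end{proof}

\section{Every algorithm is a low-degree polynomial in a hidden eigenvalue}\label{sec:poly}

\begin{definition}[hidden eigenvalue]
Let $u$ be a uniformly random unit vector in $\R^N$, and let $G,G'$ be GOE matrices, all independent. For $x\in[-2,2]$ and $\gamma\in(0,1)$, let $\mathcal D_{x,\gamma}$ be the distribution of
\[
\gamma\big((I-uu^T)G(I-uu^T)+x\,uu^T\big)+\sqrt{1-\gamma^2}\,G' .
\]
Let $\mathcal L_{x,\gamma}$ be its density with respect to the GOE.
\end{definition}

Let $\Pi_u$ be the orthogonal projection of $\Sym_N$ onto $\mathcal W_u=\{uw^T+wu^T:w\in\R^N\}$. Given $u$, the matrix above is Gaussian with mean $\gamma x\,uu^T$ and covariance $\sigma^2(\mathrm{Id}-\gamma^2\Pi_u)$.

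\begin{theorem}\label{thm:poly}
Let $\gamma=\sqrt{1-L^{-2}}$. For a $qN$-query algorithm with $q\le L$, let $\Psi(x)$ be the probability that it accepts a matrix drawn from $\mathcal D_{x,\gamma}$. There is a polynomial of degree $O(q+\log N)$ that is within $N^{-2}$ of $\Psi$ on all of $[-2,2]$.
\end{theorem}

By averaging over the coins, we may assume that the algorithm is deterministic. We expand $\mathcal L_{x,\gamma}$ in Hermite polynomials. Lemma~\ref{lem:second} controls the very high degrees, and Lemma~\ref{lem:expand} identifies what the transcript sees of each degree. Lemmas~\ref{lem:two} and~\ref{lem:sphere} control the intermediate degrees. All $L^2$ norms of functions of the input are taken under the GOE.

\begin{lemma}\label{lem:second}
For $|x|\le2$ and every $\gamma\in(0,1)$, we have $\|\mathcal L_{x,\gamma}\|_2^2\le41\sqrt N(1-\gamma^4)^{-3/2}$.
\end{lemma}
\begin{proof}
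Let $\mathcal L_u$ be the density conditional on $u$. For any orthonormal basis $(e_l)$ of $\mathcal W_u$,
\[
\mathcal L_u(A)=\prod_lm_\gamma\big(x\ip{uu^T}{e_l}/\sigma,\ \ip{A}{e_l}/\sigma\big).
\]
Take an independent copy $u'$ of $u$, and put $s=u\cdot u'$ and $b=\gamma^2$. We pair up orthonormal bases of $\mathcal W_u$ and $\mathcal W_{u'}$ so that different pairs are orthogonal.
\begin{itemize}
\item For $w$ in an orthonormal basis of $\{u,u'\}^\perp$, pair $(uw^T+wu^T)/\sqrt2$ with $(u'w^T+wu'^T)/\sqrt2$. These $N-2$ pairs have inner product $s$ and are orthogonal to $uu^T$ and $u'u'^T$.
\item The unit vector $X=(uu'^T+u'u^T)/\sqrt{2+2s^2}$ lies in both spaces. Pair it with itself. The matrices $uu^T$ and $u'u'^T$ have the same coordinate along $X$, with square $\frac{2s^2}{1+s^2}$.
\item The last pair consists of the normalized components of $uu^T$ and $u'u'^T$ orthogonal to $X$. These components have squared norm $\frac{1-s^2}{1+s^2}$, and the inner product after normalization is $-s^2$.
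\end{itemize}
Use~\eqref{eq:mehler} and $m_r(\alpha,\alpha)=(1-r^2)^{-1/2}e^{r\alpha^2/(1+r)}$. This gives
\[
\E[\mathcal L_u\mathcal L_{u'}]=(1-b^2s^2)^{-\frac{N-2}2}(1-b^2)^{-\frac12}(1-b^2s^4)^{-\frac12}\,e^{Nh},
\]
where
\[
h=\frac{x^2}{2(1+s^2)}\Big(\frac{2bs^2}{1+b}-\frac{bs^2(1-s^2)}{1-bs^2}\Big)=\frac{x^2b\,\omega}{2(1+b)},\qquad\omega=\frac{(1-b)s^2}{1-bs^2}\in[0,1].
\]
Since $x^2\le4$, we have $h\le1$. We also have
\[
h\le\frac{(1+b)\omega}2\le\frac12\int_0^\omega\frac{(1+b)\,dz}{(1+bz)(1-z)}=\frac12\log\frac{1+b\omega}{1-\omega}=\frac12\log\frac{1-b^2s^2}{1-s^2}.
\]
Apply the first bound to $e^{3h}$ and the second to $e^{(N-3)h}$. We obtain
\[
\E[\mathcal L_u\mathcal L_{u'}]\le e^3(1-b^2)^{-3/2}(1-s^2)^{-(N-3)/2}.
\]
The density of $s$ on $[-1,1]$ is at most $\sqrt N(1-s^2)^{(N-3)/2}$. Integrating over $s$ finishes the proof. \qed
\end{proof}

For a complex symmetric matrix $B$, let $p_k(B)$ be the coefficient of $\lambda^k$ in
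\[
\exp\Big(\frac{\lambda\ip BY}{\sigma^2}-\frac{\lambda^2\ip{B}{P(B)}}{2\sigma^2}\Big).
\]
It is a homogeneous polynomial of degree $k$ in $B$, determined by the transcript. Let $v\sim N(0,I/N)$ and $z\sim N(0,\sigma^2)$ be independent of each other and of $u$. With $\mathrm i=\sqrt{-1}$, define
\[
B_x=(x+z)uu^T+\mathrm i\,(uv^T+vu^T),\qquad\varphi_k(x)=\E_{u,v,z}p_k(B_x).
\]
Note that $\varphi_k$ is a polynomial in $x$ of degree at most $k$.

\begin{lemma}\label{lem:expand}
The decomposition of $\mathcal L_{x,\gamma}$ by Hermite degree has the form $\sum_k\gamma^kh_k$, where $h_k$ depends on $x$ but not on $\gamma$. Under the GOE, the conditional expectation of $h_k$ given the transcript is $\varphi_k(x)$.
\end{lemma}
\begin{proof}
Let $e_B(A)=\exp(\ip BA/\sigma^2-\ip BB/(2\sigma^2))$, and let $e_{B,k}$ be its homogeneous part of degree $k$ in $B$. Then $e_{B,k}$ has pure Hermite degree $k$, and $\E[e_{B,k}e_X]=(\ip BX/\sigma^2)^k/k!$ for $X\in\Sym_N$.

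Given $u$, the variable $\ip{B_x}X$ is a complex linear combination of Gaussians with mean $x\,u^TXu$. The expected square of its centered version is
\[
\sigma^2(u^TXu)^2-2\sigma^2|Xu|^2=-\sigma^2\|\Pi_uX\|_F^2 .
\]
It follows that
\[
\E[\mathcal L_{x,\gamma}e_X]=\E_u\exp\Big(\frac{\gamma x\,u^TXu}{\sigma^2}-\frac{\gamma^2\|\Pi_uX\|_F^2}{2\sigma^2}\Big)=\sum_k\frac{\gamma^k}{k!}\E\big(\ip{B_x}X/\sigma^2\big)^k .
\]
The homogeneous parts of this function of $X$ determine the Hermite components of $\mathcal L_{x,\gamma}$. So $h_k=\E_{u,v,z}e_{B_x,k}$. Given the transcript, the input is distributed as $Y+G'-P(G')$. Hence the conditional expectation of $e_{B,k}$ is $p_k(B)$. \qed
\end{proof}

Call a transcript \emph{good} if it satisfies the conclusions of Theorem~\ref{thm:depth}. We first bound $p_k$ on a simpler random matrix. For independent standard Gaussian vectors $g_1,g_2\in\R^N$, put
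\[
\Phi_k(\xi_1,\xi_2)=\E p_k\big((\xi_1g_1g_1^T+\xi_2g_2g_2^T)/N\big).
\]

\begin{lemma}\label{lem:two}
For a good transcript, all $k\le L^3$ and all complex $\xi_1,\xi_2$,
\[
|\Phi_k(\xi_1,\xi_2)|\le N\big(\max(|\xi_1|,|\xi_2|)/\rho\big)^k .
\]
\end{lemma}
\begin{proof}
By homogeneity, it suffices to prove $|\Phi_k|\le N$ when $|\xi_1|,|\xi_2|\le\rho$. Put $g=(g_1,g_2)$ and $\hat M_j=\diag(\xi_1M_j,\xi_2M_j)$. Then $\Phi_k$ is the expected coefficient of $\lambda^k$ in
\[
\exp\Big(\frac\lambda2\sum_{a=1}^2\xi_ag_a^TYg_a-\frac{\lambda^2}{4N}\sum_j(g^T\hat M_jg)^2\Big).
\]
For a homogeneous polynomial $F$ in $g$, write ${:}F{:}$ for its Hermite component of top degree. For every complex symmetric $M$,
\[
(g^TMg)^2={:}(g^TMg)^2{:}+2(\tr M)\,{:}g^TMg{:}+4g^TM^2g-2\tr M^2+(\tr M)^2 .
\]
Therefore
\[
\frac1{4N}\sum_j(g^T\hat M_jg)^2=Q(g)+\sum_{a=1}^2\xi_a^2\Big(\frac{g_a^TKg_a}2-\frac{\tr K}4\Big)+\zeta ,
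\]
where $\zeta=(\xi_1+\xi_2)^2\|P(I)\|_F^2/(4N)$ satisfies $|\zeta|\le4$, and
\[
Q(g)=\frac1{4N}\sum_j\Big({:}(g^T\hat M_jg)^2{:}+2(\tr\hat M_j)\,{:}g^T\hat M_jg{:}\Big).
\]

Let $R=\diag(T(\lambda\xi_1)^{-1},T(\lambda\xi_2)^{-1})$. Let $\langle\cdot\rangle_R$ be the linear functional on polynomials given by Wick's formula with covariance $R$. Expand $e^{-\lambda^2Q}$ in powers of $Q$, and for small $\lambda$ perform the Gaussian integral in each term. Terms $Q^l$ with $l>L^3$ do not contribute to $\lambda^k$. So $\Phi_k$ is the $k$th Taylor coefficient of
\begin{equation}\label{eq:gen}
e^{\Lambda(\lambda\xi_1)+\Lambda(\lambda\xi_2)-\lambda^2\zeta}\sum_{0\le l\le L^3}\frac{(-\lambda^2)^l}{l!}\langle Q^l\rangle_R .
\end{equation}
For a good transcript this function is analytic on $|\lambda|\le1$, and its first factor is at most $N/2$ in absolute value. By Cauchy's estimate, it remains to bound the sum by $2$ on this disk.

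The matrix $R$ is complex symmetric, and $\Gamma=R-I$ satisfies $\|\Gamma\|_F\le\poly(L)$. Takagi's factorization gives $R=FF^T$ with $\|F\|^2=\|R\|$. Then $\langle Q^l\rangle_R=\E Q(Fg)^l$.

The quartic part of $Q$ is ${:}\mathcal T(g,g,g,g){:}$, where $\mathcal T$ is the symmetrization of $\frac1{4N}\sum_j\hat M_j\otimes\hat M_j$. The $\hat M_j$ are orthogonal, so $\|\mathcal T\|_F=O(\sqrt t/N)$. Evaluated at $Fg$, this part has the Hermite decomposition
\[
{:}\mathcal T(Fg,Fg,Fg,Fg){:}\;+\;6\,{:}\mathcal T(\Gamma,Fg,Fg){:}\;+\;3\,\mathcal T(\Gamma,\Gamma),
\]
where $\Gamma$ is contracted with two slots of $\mathcal T$. Its $L^2$ norm is therefore $O(\|\mathcal T\|_F(\|R\|+\|\Gamma\|_F)^2)$.

The quadratic part of $Q$ is ${:}g^TXg{:}$ with
\[
X=\frac{\xi_1+\xi_2}{2N}\diag\big(\xi_1P(I),\xi_2P(I)\big),\qquad\|X\|_F=O(N^{-1/2}).
\]
Evaluated at $Fg$, it equals ${:}g^TF^TXFg{:}+\ip X\Gamma$. Altogether $\|Q(Fg)\|_2\le\poly(L)N^{-1/2}$. By hypercontractivity, $|\langle Q^l\rangle_R|\le(2l^2\poly(L)N^{-1/2})^l\le2^{-l}$ for $1\le l\le L^3$. The sum in~\eqref{eq:gen} is thus at most $2$. \qed
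\end{proof}

\begin{lemma}\label{lem:sphere}
For a good transcript, $k\le L^3$ and $|x|\le2$, we have $|\varphi_k(x)|=O(N\rho^{-k})$.
\end{lemma}
\begin{proof}
Put $F(\alpha,\beta)=\E p_k(\alpha uu^T+\beta(uv^T+vu^T))$, so that $\varphi_k(x)=\E_zF(x+z,\mathrm i)$. Let $\tilde F$ be the same expectation with $u$ replaced by an independent $\tilde u\sim N(0,I/N)$. By the symmetry $v\mapsto-v$, both are polynomials in $\alpha$ and $\beta^2$.

The matrix in the definition of $\tilde F$ is $XDX^T$, where $X=(\tilde u\ v)$ and $D=\left(\begin{smallmatrix}\alpha&\beta\\\beta&0\end{smallmatrix}\right)$. The distribution of $X$ is invariant under rotations on the right. For real $\alpha,\beta$ we can therefore diagonalize $D$, which gives
\begin{equation}\label{eq:diag}
\tilde F(\alpha,\beta)=\Phi_k(\xi_1,\xi_2)\qquad\text{whenever}\quad\xi_1+\xi_2=\alpha,\quad\xi_1\xi_2=-\beta^2 .
\end{equation}
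As $\Phi_k$ is a symmetric polynomial, \eqref{eq:diag} also holds for complex $\alpha,\beta$.

The coefficient of $\alpha^a\beta^{2l}$ is the expectation of a polynomial that is homogeneous in $u$ of degree $2m$, where $m=a+l$. So the coefficient in $F$ equals the coefficient in $\tilde F$ divided by
\[
\E|\tilde u|^{2m}=\frac{(r+m-1)!}{r^m(r-1)!},\qquad r=N/2 .
\]
Let $w(\omega)=e^{\mathrm ir\omega}(1+\mathrm i\omega)^{-r}$. The residue theorem gives
\[
\int_\R w(\omega)(1+\mathrm i\omega)^{-m}d\omega=\frac{2\pi r^{r+m-1}e^{-r}}{(r+m-1)!}=\frac{Z}{\E|\tilde u|^{2m}},
\]
where $Z=2\pi r^re^{-r}/r!=\Theta(N^{-1/2})$. Together with~\eqref{eq:diag}, this shows that
\[
\varphi_k(x)=\frac1Z\E_z\int_\R w(\omega)\,\Phi_k(\xi_1,\xi_2)\,d\omega ,
\]
where $\xi_1,\xi_2$ are the roots of $(1+\mathrm i\omega)\xi^2-(x+z)\xi+1$.

These roots always satisfy $|\xi|\le3+|z|$. If $|\omega|,|z|\le N^{-1/3}$, they satisfy $|\xi^2-x\xi+1|=O(N^{-1/3})$. Both zeros of $\xi^2-x\xi+1$ lie on the unit circle, since $|x|\le2$. So in this region $|\xi|\le1+O(N^{-1/6})$, and $|\xi|^k=O(1)$. Since $|w(\omega)|=(1+\omega^2)^{-N/4}$ has integral $O(Z)$, Lemma~\ref{lem:two} bounds the contribution of this region by $O(N\rho^{-k})$. The remaining region contributes at most $N\rho^{-k}3^k\exp(-\Omega(N^{1/3}))$, which is smaller because $k\le L^3$. \qed
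\end{proof}

\begin{proof}[of Theorem~\ref{thm:poly}]
Let $a$ be the indicator of acceptance, which is a function of the transcript. By Lemma~\ref{lem:expand}, with expectations under the GOE,
\[
\Psi(x)=\sum_k\gamma^k\E[ah_k]=\sum_k\gamma^k\E[a\varphi_k(x)].
\]
Let $d_0=\lceil5k_0/c_0\rceil=O(q+\log N)$. The terms with $k\le d_0$ form a polynomial in $x$ of degree at most $d_0$. We bound the other terms. Lemma~\ref{lem:second}, applied with $\sqrt\gamma$ in place of $\gamma$, gives
\[
\sum_k\gamma^k\|h_k\|_2^2\le41\sqrt NL^3\le N .
\]
By orthogonality, the terms with $k>L^3$ sum to at most $(\gamma^{L^3}N)^{1/2}\le\sqrt Ne^{-L/4}$ in absolute value.

For $d_0<k\le L^3$, split the expectation according to whether the transcript is good. By Cauchy--Schwarz and Theorem~\ref{thm:depth}, the other transcripts contribute at most $\sqrt N\cdot N^{-5}$ in total. By Lemma~\ref{lem:sphere} and $\rho^{-d_0}\le N^{-5}$, the good transcripts contribute $O(L^3N^{-4})$. The total error is less than $N^{-2}$. \qed
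\end{proof}

\section{Every estimator for $\tr f(A)$ requires $\Omega(n\deg f)$ queries}\label{sec:lb}

We now hide many eigenvalues at once. Let $N$ be the largest even integer that is at most $\eta n/4$, and let $m=n-N+1$. Keep $L=N^{c_0}$ and $\gamma=\sqrt{1-L^{-2}}$. Put $\theta=n^{-c_0/2}$ and $c=c_0/4$.

\begin{definition}[hard distribution]
For a probability measure $\mu$ on $[-1,1]$, draw the following independently:
\begin{enumerate}
\item numbers $x_1,\ldots,x_m$ from $\mu$;
\item the leading $(N-1)\times(N-1)$ block $G_0$ of an $N\times N$ GOE matrix;
\item a Haar distributed $n\times n$ orthogonal matrix $U$;
\item a matrix $G_1\in\Sym_n$ with independent $N(0,2/N)$ coordinates in an orthonormal basis.
\end{enumerate}
Let $A_0=U\big(\diag(2x_1,\ldots,2x_m)\oplus G_0\big)U^T$, and let $\mathcal A_\mu$ be the distribution of
\[
A=\frac{\gamma A_0+L^{-1}G_1}{2+\theta}.
\]
\end{definition}

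The lower bound follows from two lemmas. The first says that $\mathcal A_\mu$ and $\mathcal A_\nu$ look alike when their low moments agree. The second computes $\tr f(A)$.

\begin{lemma}\label{lem:hybrid}
There are absolute constants $C,c_1>0$ with the following property. Let $C\log n\le d\le L$, and let $\mu$ and $\nu$ have the same moments up to degree $d-1$. Then every algorithm with at most $c_1\eta nd$ linear queries has acceptance probabilities on $\mathcal A_\mu$ and $\mathcal A_\nu$ that differ by $o(1)$.
\end{lemma}
\begin{proof}
Let $q=\lceil c_1\eta nd/N\rceil\le5c_1d+1$. If $c_1$ is small and $C$ is large, then $q\le L$ and the degree in Theorem~\ref{thm:poly} is at most $d-1$.

Change the distributions of $x_1,\ldots,x_m$ from $\mu$ to $\nu$ one at a time. Consider the step that changes $x_i$. Let $\mathcal I$ be the set of $N$ coordinates occupied by $x_i$ and $G_0$. Replacing $U$ by $UO$, where $O$ is an independent Haar orthogonal matrix acting on the coordinates in $\mathcal I$, does not change the distribution of $A$.

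Condition on $U$, on the other $x_j$, and on the entries of $U^TG_1U$ outside the block $\mathcal I\times\mathcal I$. This fixes all entries of $(2+\theta)U^TAU$ outside that block. Given $x_i$, the block itself has distribution $\mathcal D_{2x_i,\gamma}$. Each query to $A$ is now a known constant plus one linear query to the block. By Theorem~\ref{thm:poly}, the conditional acceptance probability is within $N^{-2}$ of a polynomial in $x_i$ of degree at most $d-1$. This polynomial has the same mean under $\mu$ and $\nu$. So each step changes the acceptance probability by at most $2N^{-2}$, and the total change is at most $2nN^{-2}=o(1)$. \qed
\end{proof}

\begin{lemma}\label{lem:value}
Let $\Lip(f)\le n^c\eps$. There is a number $\tau$ that does not depend on $\mu$ such that, with probability $1-o(1)$, a matrix $A\sim\mathcal A_\mu$ satisfies
\[
\|A\|\le1\qquad\text{and}\qquad\tr f(A)=m\int f\,d\mu+\tau+o(\eps n).
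\]
The $o(\cdot)$ terms are uniform in $f$, $\eps$ and $\mu$.
\end{lemma}
\begin{proof}
With probability $1-o(1)$ we have $\|G_0\|\le2+N^{-1/4}$ and $\|G_1\|\le3\sqrt{n/N}$. For large $n$, these give $\|A\|\le1$ and $\|A-A_0/2\|=O(\theta)$. Extend $f$ to $\R$ by constants on either side of $[-1,1]$. By Weyl's inequality, $\tr f(A)$ is within $O(n\theta\Lip(f))=o(\eps n)$ of
\[
\tr f(A_0/2)=\sum_if(x_i)+\tr f(G_0/2).
\]
The first term has variance $O(n\Lip(f)^2)$. By the Hoffman--Wielandt inequality, the second term is a $\sqrt N\Lip(f)$-Lipschitz function of $G_0$ in the Frobenius norm. Its variance is therefore $O(\Lip(f)^2)$ by the Gaussian Poincar\'e inequality. Take $\tau=\E\tr f(G_0/2)$ and apply Chebyshev's inequality. \qed
\end{proof}

\begin{proof}[of Theorems~\ref{thm:main1} and~\ref{thm:main2}]
Let $d=\deg_{(1+\eta)\eps}(f)\ge C\log n$. Jackson's bound gives $d=O(n^c)$, so $d\le L$. Proposition~\ref{prop:dual} provides $\mu$ and $\nu$ with the same moments up to degree $d-1$ and
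\[
m\int f\,d\mu-m\int f\,d\nu>2(1+\eta)(1-\eta/4)\eps n\ge2(1+\eta/2)\eps n .
\]
Suppose that an algorithm estimates $\tr f(A)$ within $(1+\eta/4)\eps n$ with probability at least $3/5$ whenever $\|A\|\le1$. Accept when its output exceeds $\tau+\frac m2\int f\,d(\mu+\nu)$. By Lemma~\ref{lem:value}, this test accepts $\mathcal A_\mu$ with probability at least $3/5-o(1)$, and it accepts $\mathcal A_\nu$ with probability at most $2/5+o(1)$. By Lemma~\ref{lem:hybrid}, the algorithm makes more than $c_1\eta nd$ queries. This proves the lower bound in Theorem~\ref{thm:main1}.

Next, let $b$ be uniform in $\{-1,1\}^n$. For $X\in\Sym_n$ and any scalar $\alpha$, the variable $b^TXb$ has mean $\tr X$ and variance at most $2\|X-\alpha I\|_F^2$~\cite{Hut89}. Hence $b^Tf(A)b=\tr f(A)+o(\eps n)$ with probability $1-o(1)$. If $|v-f(A)b|\le\eps|b|$, then $b^Tv$ is within $\eps n$ of $b^Tf(A)b$. So an algorithm as in Theorem~\ref{thm:main2} yields an estimate of the kind just considered, and the same lower bound applies.

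For the upper bounds, the identity
\[
4e_i^TAx=(x+e_i)^TA(x+e_i)-(x-e_i)^TA(x-e_i)
\]
computes a product $Ax$ with $2n$ quadratic form queries. For a polynomial $p$ of degree $d'$, computing $p(A)b$ takes $d'$ products, and computing $b^Tp(A)b$ takes $\lceil d'/2\rceil$. For Theorem~\ref{thm:main2}, output $p(A)b$ with $p$ within $\eps$ of $f$. For Theorem~\ref{thm:main1}, output $b^Tp(A)b$ with $p$ within $(1-\eta)\eps$ of $f$ and $b$ random as above. Its bias is at most $(1-\eta)\eps n$, and its variance is at most $2n(\Lip(f)+\eps)^2=o(\eps^2n^2)$. \qed
\end{proof}

\section{Log-determinants, linear systems and the nuclear norm}\label{sec:app}

\begin{proof}[of Corollary~\ref{cor:main}]
We apply Theorems~\ref{thm:main1} and~\ref{thm:main2} with $\eta=1/2$. Map $[1,\kappa]$ affinely onto $[-1,1]$. This does not change the number of queries, and it turns $\log y$ and $1/y$ into functions with Lipschitz constant at most $\kappa$. Put $r=\frac{\sqrt\kappa-1}{\sqrt\kappa+1}$ and $y=\frac{\kappa+1}2-\frac{\kappa-1}2\cos\phi$. The Chebyshev expansions are
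\[
\log y=\mathrm{const}-2\sum_{k\ge1}\frac{r^k}k\cos k\phi,\qquad\frac1y=\frac1{\sqrt\kappa}\Big(1+2\sum_{k\ge1}r^k\cos k\phi\Big).
\]
Since $1/\sqrt\kappa\le1-r\le2/\sqrt\kappa$, truncation gives $E_d\le2r^d$ for both functions when $d\ge\sqrt\kappa$.

For a lower bound on $E_d$ with $d\ge1$, use the de la Vall\'ee Poussin mean. It multiplies the $k$th coefficient by a number in $[0,1]$, equal to $1$ for $k\le d$ and to $0$ for $k\ge2d$, and its error is at most $4E_d$~\cite{DL93}. In each expansion the nonconstant coefficients have the same sign. Evaluating at $\phi=0$ shows that $4E_d$ is at least the sum of the absolute values of the coefficients with $k\ge2d$. In both cases this sum is at least $r^{4d}$.

As $\log(1/r)=\Theta(1/\sqrt\kappa)$, both functions have $\deg_{\eps/2}$ and $\deg_{3\eps/2}$ of order $\sqrt\kappa\log\frac1\eps$ when $\eps\le\eps_0$. Theorem~\ref{thm:main1} now gives the bounds for $\log\det A$ and $\tr A^{-1}$.

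Since $A\succeq I$, the inequality $|Av-b|\le\eps|b|$ implies $|v-A^{-1}b|\le\eps|b|$. So Theorem~\ref{thm:main2} gives the lower bound for linear systems. The Chebyshev iteration reaches this residual with $O(\sqrt\kappa\log\frac1\eps)$ products, which matches it.

Finally, the nuclear norm is $\tr f(A)$ for $f(x)=|x|$. Bernstein's theorem $E_d(|x|)=\Theta(1/d)$~\cite{DL93} and Theorem~\ref{thm:main1} give $\Theta(n/\eps)$. \qed
\end{proof}

\end{document}
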